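# Minimax and Bayes Optimal Adaptive Linear-Quadratic Control

Claude

*Autonomous unpublished manuscript*

## Abstract

This study determines the leading constant of the regret in the adaptive control of an unknown linear system with quadratic cost. The optimal order $\sqrt T$ is known, but existing upper and lower bounds differ by numerical and system-dependent factors. We show that the optimal regret is $(\Gamma+o(1))\sqrt T$, where $\Gamma$ is an explicit function of the Riccati solution and the optimal closed loop. One strategy attains $\Gamma$ under both the minimax and the Bayes criteria, and no strategy improves on it on a set of systems of positive measure. When the horizon is unknown, the constant grows by a factor of at least $3/(2\sqrt2)$. Under the Bayes criterion, this factor is exact in the limit of large effective state dimension. The lower bounds resemble the nuisance-shift argument that Kato (2025) developed for best-arm identification.

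**Keywords:** adaptive control; linear-quadratic regulator; regret; minimax optimality; Bayes optimality; adaptive experimental design

## 1 Introduction

We study the *adaptive linear-quadratic regulator* (LQR), also known as online LQR. It is the basic model of reinforcement learning with continuous states and actions (Abbasi-Yadkori and Szepesvári, 2011; Tsiamis et al., 2023).

A controller that applies a fixed feedback gain learns only the resulting closed loop, which does not determine the optimal gain. It must therefore vary its inputs, and this is costly. The best tradeoff gives regret of order $\sqrt T$ (Simchowitz and Foster, 2020). To our knowledge, the optimal coefficient of $\sqrt T$ has remained open, even for scalar systems.

We determine this coefficient in every dimension. Our strategy, Pilot, Probe, and Commit (PPC), attains it without knowing the system, the noise covariance, or the prior. A second strategy, Extrapolated Certainty Equivalence (ECE), treats the case of an unknown horizon.

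### 1.1 Setup

The state $x_t\in\mathbb R^d$ and the input $u_t\in\mathbb R^p$ satisfy
$$x_{t+1}=Ax_t+Bu_t+w_t,\qquad x_0=0,$$
where the $w_t$ are independent $\mathcal N(0,W)$ vectors with $W\succ0$. The cost matrices $Q,R\succ0$ are known, and $\theta=[A\ B]$ is unknown. As is standard, a stabilizing gain $K_0$ is given. The parameter space is the open set
$$\Theta=\{\theta: A+BK_0\text{ has spectral radius below }1,\ A\ne0\}.$$

**Strategies.** Given the horizon $T$, a strategy chooses $u_t$ as a measurable function of $x_0,\dots,x_t$ and an independent random seed. We write $\mathcal A$ for the class of all strategies. A strategy is *horizon-free* if its rule does not depend on $T$. The lower bounds allow strategies to know $W$ and the prior.

**Regret.** Let $P$ be the positive definite solution of the Riccati equation
$$P=Q+A^\top PA-A^\top PB(R+B^\top PB)^{-1}B^\top PA.$$
The optimal average cost is $\operatorname{tr}(PW)$, and the regret of a strategy $\delta$ is
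$$\mathrm{Regret}^\delta_T(\theta)=\mathbb E_\theta\sum_{t<T}\big(x_t^\top Qx_t+u_t^\top Ru_t\big)-T\operatorname{tr}(PW).$$

**Notation.** The Euclidean or Frobenius norm is $|\cdot|$. The positive part of a symmetric matrix $X$ is $X_+$. A standard Gaussian matrix has independent $\mathcal N(0,1)$ entries. Constants $C$ may depend on $Q,R,W,K_0$ and on the compact subset of $\Theta$ under consideration.

### 1.2 Main Results

Let $F$ be the optimal closed-loop matrix and $\Sigma$ its stationary state covariance. The constant is
$$\Gamma(\theta)=2p\sqrt{\operatorname{tr}\big(WPF\Sigma F^\top P\big)}.$$
For example, the scalar system with $A=B=Q=R=W=1$ has $\Gamma=2\cdot5^{-1/4}\approx1.337$.

**Asymptotic minimax optimality.** If a compact set $\mathcal K\subset\Theta$ is the closure of its interior, the minimax regret over $\mathcal K$ is $(\max_{\mathcal K}\Gamma+o(1))\sqrt T$.

**Asymptotic Bayes optimality.** If a prior $H$ has a bounded density with compact support in $\Theta$, the optimal Bayes regret is $(\int\Gamma\,dH+o(1))\sqrt T$. PPC attains both values.

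**Unknown horizon.** A horizon-free strategy loses a factor of at least $3/(2\sqrt2)\approx1.061$ at almost every system. Under the Bayes criterion, ECE attains this factor up to a term of order $\sqrt{p/r}$, where $r\le d$ is an effective state dimension. We do not determine the exact horizon-free constant for fixed $r$.

**Main message.** The regret splits into the variation of the inputs around the average gain and the error of that average gain. The first part buys the information that reduces the second, and adaptivity cannot improve the rate of exchange.

**Organization.** Section 2 reviews earlier work. Sections 3 and 4 introduce the constant and the Gaussian game, and Section 5 defines the strategies. Sections 6–8 state the bounds, Section 9 outlines their proofs, and Section 10 discusses them. The appendices contain the proofs.

## 2 Literature Review

Adaptive regulation goes back to Åström and Wittenmark (1973). Lai (1986) obtains sharp logarithmic regret for minimum-variance control. With a general quadratic cost, the closed loop does not identify the optimal gain (Polderman, 1986), and the regret is polynomial.

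Abbasi-Yadkori and Szepesvári (2011) prove a $\sqrt T$ bound up to logarithmic factors. Cohen et al. (2019) and Mania et al. (2019) obtain this rate efficiently, and Jedra and Proutiere (2022) obtain it in expectation. Wang and Janson (2021) compute the exact asymptotics of one certainty-equivalent algorithm, without a matching lower bound.

Simchowitz and Foster (2020) establish the order $\sqrt{p^2dT}$, up to logarithms and powers of system norms. Cassel et al. (2020) also prove a $\sqrt T$ lower bound. Ziemann and Sandberg (2025) derive local asymptotic minimax lower bounds from the van Trees inequality. None of these bounds is matched in its constant. Table 1 summarizes the comparison.

| Result | Upper bound | Lower bound | Matching constants |
|---|---|---|---|
| Simchowitz and Foster (2020) | Order, up to logarithms | Order | No |
| Wang and Janson (2021) | Exact, for one algorithm | – | No |
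| Ziemann and Sandberg (2025) | – | System-dependent | No |
| This study | $\Gamma\sqrt T$ | $\Gamma\sqrt T$ | Yes |

*Table 1: Representative results when both $A$ and $B$ are unknown.*

Wagenmaker et al. (2021) and Lee et al. (2023) study the offline problem, where exploration is not charged to the regret. Colin et al. (2023) argue, within an approximate model of the regret, that exploration should be concentrated at the start. Our results confirm this against all strategies. A price for an unknown horizon is also known in prediction with two experts (Harvey et al., 2020).

Our method is related to that of Kato (2025). To bound every adaptive experiment, he shifts a nuisance parameter so that all actions are equally informative. Averaging under the prior removes the cost of the shift. He also completes a martingale with Gaussian noise to a fixed information level, and his strategy begins with a vanishing pilot. We use the last two devices, and our lower bounds resemble the first. In our setting the nuisance parameter is $A$, and the shift depends on the observed trajectory.

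Several other ingredients are borrowed. Simchowitz and Foster (2020) use the perturbation $[-\Delta K,\ \Delta]$, its effect on the optimal gain, and the least-squares gain as an estimator. Keskin and Zeevi (2014) measure information by the spread of actions around their average. Recursive residuals are due to Brown et al. (1975), and combining batchwise estimates with fixed weights is related to Zhang et al. (2020).

## 3 System Model

For a stabilizable $\theta$, put
$$\Lambda=R+B^\top PB,\qquad K=-\Lambda^{-1}B^\top PA,\qquad F=A+BK,\qquad \Sigma=F\Sigma F^\top+W.$$
We write $K(\theta)$ when the argument matters.

**Definition 3.1 (Exact constant).** Let
$$M=\Sigma^{1/2}F^\top PW^{1/2},\qquad \gamma=|M|^2,\qquad \Gamma=2p\sqrt\gamma,\qquad r=\gamma^2/|MM^\top|^2.$$

Since $RK+B^\top PF=0$, the equality $F=0$ forces $K=0$ and $A=0$. Hence $\gamma>0$ on $\Theta$, and $1\le r\le d$.

For $X\in\mathbb R^{p\times d}$ and $\Delta\in\mathbb R^{d\times p}$, define
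$$\|X\|_\theta=|\Lambda^{1/2}X\Sigma^{1/2}|,\qquad \mathcal L\Delta=-\Lambda^{-1}\Delta^\top PF.$$

**Lemma 3.2 (Sensitivity of the gain).** The quantities above are smooth on $\Theta$. Uniformly over compact sets of $\theta$, bounded $K'$, and small $E$ and $\Delta$,
$$K\big(\theta+[E-\Delta K',\ \Delta]\big)=K+\mathcal L\Delta+O\big(|E|+|\Delta||K'-K|+|\Delta|^2\big).$$

Define the loss $L_t=\sum_{s<t}|\Lambda^{1/2}(u_s-Kx_s)|^2$.

**Lemma 3.3 (Regret and loss).** Uniformly over strategies and compact subsets of $\Theta$,
$$(1-o(1))\,\mathbb E_\theta L_{T-\lceil\sqrt T\rceil}-C\ \le\ \mathrm{Regret}_T(\theta)\ \le\ \mathbb E_\theta L_T.$$

**Assumption 3.4 (Prior).** The prior $H$ has a bounded Lebesgue density with compact support in $\Theta$.

We write $\mathbb P_H$ and $\mathbb E_H$ for the joint law of $\theta\sim H$ and the trajectory.

## 4 Sequential Gaussian Game

Regress the inputs and the next states on the current states:
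$$V_t=I+\sum_{s<t}x_sx_s^\top,\qquad \bar K_t=\Big(\sum_{s<t}u_sx_s^\top\Big)V_t^{-1},\qquad \bar F_t=\Big(\sum_{s<t}x_{s+1}x_s^\top\Big)V_t^{-1}.$$
We call $\bar K_t$ the *average gain* and $G_t=\sum_{s<t}u_su_s^\top-\bar K_tV_t\bar K_t^\top$ the *information*. Completing the square gives, for every $K'$,
$$\sum_{s<t}(u_s-K'x_s)(u_s-K'x_s)^\top+K'K'^\top=G_t+(\bar K_t-K')V_t(\bar K_t-K')^\top.\tag{1}$$
In particular, $G_t\succeq0$ and
$$L_t=\operatorname{tr}(\Lambda G_t)+\operatorname{tr}\big(\Lambda(\bar K_t-K)V_t(\bar K_t-K)^\top\big)-\operatorname{tr}(\Lambda KK^\top).\tag{2}$$

Suppose that $B$ moves by $\Delta$. If $A$ simultaneously moves by $-\Delta\bar K_t$, the curvature of the log-likelihood is controlled by $G_t$, however the inputs were chosen. This gives the following bound.

**Lemma 4.1 (Shifted alternatives).** Let $H$ satisfy Assumption 3.4. Along a sequence $N\to\infty$, let a strategy, a time $t$, and an estimator $\check K$ based on the history up to $x_t$ be given for each $N$. Suppose that, under $\mathbb P_H$, we have $\bar K_t-K\to0$ in probability and
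$$\big(\theta,\ N^{-1/2}G_t,\ N^{1/4}(\check K-K)\big)\xrightarrow{d}(\theta,G,X).$$
Then, almost surely,
$$\mathbb E\big[\|X\|_\theta^2\mid\theta,G\big]\ \ge\ \frac{\gamma p^2}{\operatorname{tr}(\Lambda G)}.$$

Thus a strategy that spends $g$ on the first term of (2) pays about $T\gamma p^2/g$ on the second. The minimum of the sum is $\Gamma\sqrt T$.

The underlying Gaussian experiment can be written down exactly. Define the recursive residuals
$$\rho_t=\frac{u_t-\bar K_tx_t}{(1+x_t^\top V_t^{-1}x_t)^{1/2}},\qquad y_t=\frac{x_{t+1}-\bar F_tx_t}{(1+x_t^\top V_t^{-1}x_t)^{1/2}}.$$
Let $\mathbb G$ be the joint law when $A$ has independent $\mathcal N(0,W)$ columns and $B$ is an independent standard Gaussian matrix.

**Lemma 4.2 (Gaussian experiment).** We have $G_t=\sum_{s<t}\rho_s\rho_s^\top$. Under $\mathbb G$, the vector $\omega_t=y_t-B\rho_t$ is $\mathcal N(0,W)$ conditionally on $B$, the seed, and $x_0,\dots,x_t$.

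## 5 The Strategies

Let $\eta_t$ be independent $\mathcal N(0,I_p)$ vectors. Both strategies use two subroutines with a scale parameter $N$. Put $\ell=\log^2N$.

**Pilot.** Apply $u_t=K_0x_t+\eta_t$ for $\lceil N^{2/5}\rceil$ rounds. Regress $x_{t+1}$ on $(x_t,u_t)$ over these rounds, obtaining the least-squares estimate $\tilde\theta$ and the residual covariance $\tilde W$. Compute $\tilde K,\tilde\Lambda,\tilde\Sigma,\tilde\gamma$ from $(\tilde\theta,\tilde W)$. They are left undefined unless $\tilde\theta$ is unique and stabilizable, $\tilde W\succ0$, and $\tilde\gamma>0$.

**Guarded block with gain $K'$ and covariance $S$.** Apply $u_t=K'x_t+S^{1/2}\eta_t$. Once $|x_t|>\ell$, apply $u_t=K_0x_t$ for the rest of the block. Do so from the start if $K'$ or $S$ is undefined or has norm above $\ell$.

**Algorithm 1: Pilot, Probe, and Commit (PPC).** Set $N=T$ and $m=\lceil T^{3/4}\rceil$.

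1. Run a pilot.
2. Run a guarded block of $m$ rounds with gain $\tilde K$ and covariance $S=m^{-1}\sqrt{\tilde\gamma T}\,\tilde\Lambda^{-1}$.
3. Let $\hat\theta$ be the least-squares estimate from this block. Until time $T$, run a guarded block with gain $K(\hat\theta)$ and covariance $0$.

The horizon-free strategy has a parameter $\beta\in(1,3/2)$. Put
$$a=1-\beta^{-1},\qquad k=\tfrac52,\qquad \alpha^2=\frac{ak^2}{1-\sqrt\beta\,(1-ak)^2},\qquad t_j=\lceil\beta^j\rceil,\qquad m_j=t_{j+1}-t_j.$$
Epoch $j$ consists of the rounds $t_j\le t<t_{j+1}$. Fix $j_0$ such that every epoch $j\ge j_0$ is longer than its pilot.

**Algorithm 2: Extrapolated Certainty Equivalence (ECE).** Apply $u_t=K_0x_t$ before epoch $j_0$, and set $\hat B_{j_0}=0$ and $K^\circ_{j_0}=K_0$. In epoch $j\ge j_0$, set $N=t_j$ and proceed as follows.

1. Run a pilot.
2. Set $\hat K_j=K\big([\bar F_{t_j}-\hat B_j\bar K_{t_j},\ \hat B_j]\big)$. Replace it by $\tilde K$ unless it is defined and within $N^{-1/6}$ of $\tilde K$. If the result is undefined or has norm above $\ell$, replace it by $K_0$.
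3. Set $U_j=k(\hat K_j-K_j^\circ)$ and $\tau_j=\alpha\sqrt{\tilde\gamma}\,(\sqrt{t_{j+1}}-\sqrt{t_j})$. For the rest of the epoch, run a guarded block with gain $K^{\mathrm{ep}}_j=K_j^\circ+U_j$ and covariance $S_j$ given by
$$m_j\tilde\Lambda^{1/2}S_j\tilde\Lambda^{1/2}=\big(\tau_jI-at_j\tilde\Lambda^{1/2}U_j\tilde\Sigma U_j^\top\tilde\Lambda^{1/2}\big)_+.$$
4. With sums over this block, set $B_j^\dagger=(\sum y_t\rho_t^\top)(\sum\rho_t\rho_t^\top)^{-1}$. Replace it by $0$ if it is undefined or has norm above $\ell$. Update
$$\hat B_{j+1}=\beta^{-1/2}\hat B_j+(1-\beta^{-1/2})B_j^\dagger,\qquad K^\circ_{j+1}=K_j^\circ+aU_j.$$

Here $K_j^\circ$ tracks the average gain. ECE moves from it toward the certainty-equivalent gain and overshoots by the factor $5/2$. It adds noise only in directions where this move yields too little information.

## 6 Asymptotic Minimax Optimality

**Theorem 6.1 (Minimax lower bound).** Let $\mathcal K\subset\Theta$ be nonempty, compact, and the closure of its interior. Then
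$$\inf_{\delta\in\mathcal A}\liminf_{T\to\infty}T^{-1/2}\sup_{\theta\in\mathcal K}\mathrm{Regret}_T^\delta(\theta)\ \ge\ \max_{\theta\in\mathcal K}\Gamma(\theta).$$

**Theorem 6.2 (Worst-case upper bound).** For every $\varepsilon>0$, uniformly over compact subsets of $\Theta$,
$$\mathrm{Regret}_T^{\mathrm{PPC}}(\theta)\le\Gamma(\theta)\sqrt T+O(T^{2/5+\varepsilon}).$$

Appendices B and D give the proofs. Together, the two theorems yield the following.

**Corollary 6.3 (Minimax optimality).** For every $\mathcal K$ as in Theorem 6.1,
$$\lim_{T\to\infty}T^{-1/2}\sup_{\mathcal K}\mathrm{Regret}_T^{\mathrm{PPC}}=\max_{\mathcal K}\Gamma=\inf_{\delta\in\mathcal A}\liminf_{T\to\infty}T^{-1/2}\sup_{\mathcal K}\mathrm{Regret}_T^{\delta}.$$

Shrinking $\mathcal K$ to a point shows that $\Gamma(\theta)$ is the local asymptotic minimax constant.

## 7 Asymptotic Bayes Optimality

**Theorem 7.1 (Bayes lower bound).** Under Assumption 3.4,
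$$\inf_{\delta\in\mathcal A}\liminf_{T\to\infty}T^{-1/2}\int\mathrm{Regret}_T^\delta\,dH\ \ge\ \int\Gamma\,dH.$$

**Corollary 7.2 (One strategy for every prior).** For every $H$ satisfying Assumption 3.4, $T^{-1/2}\int\mathrm{Regret}_T^{\mathrm{PPC}}dH\to\int\Gamma\,dH$. Moreover, every $\delta\in\mathcal A$ satisfies
$$\limsup_{T\to\infty}T^{-1/2}\,\mathrm{Regret}_T^\delta(\theta)\ge\Gamma(\theta)\qquad\text{for Lebesgue-almost every }\theta\in\Theta.$$

*Proof.* The first claim follows by integrating Theorem 6.2 and applying Theorem 7.1. Suppose that the second fails. Then there are $\varepsilon>0$, $T_0$, and a compact set of positive measure on which $\mathrm{Regret}_T^\delta\le(\Gamma-\varepsilon)\sqrt T$ for all $T\ge T_0$. The uniform prior on this set contradicts Theorem 7.1. ∎

## 8 Unknown Horizon

**Theorem 8.1 (Horizon-free lower bound).** Under Assumption 3.4, every horizon-free strategy $\delta$ satisfies
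$$\limsup_{T\to\infty}T^{-1/2}\int\mathrm{Regret}_T^\delta\,dH\ \ge\ \frac3{2\sqrt2}\int\Gamma\,dH.$$

The argument of Corollary 7.2 then gives $\limsup_TT^{-1/2}\mathrm{Regret}_T^\delta(\theta)\ge\frac3{2\sqrt2}\Gamma(\theta)$ for almost every $\theta$.

**Theorem 8.2 (Horizon-free upper bound).** For every $\varepsilon>0$ there is a $\beta$, depending only on $\varepsilon$, such that every prior satisfying Assumption 3.4 has
$$\limsup_{T\to\infty}T^{-1/2}\int\mathrm{Regret}_T^{\mathrm{ECE}}\,dH\le\Big(\frac3{2\sqrt2}+\varepsilon\Big)\int\Big(1+\frac5{18}\min\Big\{2,\sqrt{\frac{p+1}r}\Big\}\Big)\Gamma\,dH.$$

The two bounds meet as $r/p\to\infty$. For an example, fix $p$ and let $A=\frac12I_d$, let $B$ consist of $p$ coordinate vectors, and let $Q,R,W$ be identity matrices. Then $M$ is diagonal and $r/d\to1$ as $d\to\infty$. Hence no factor larger than $3/(2\sqrt2)$ is valid in all dimensions.

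## 9 Structure of the Proofs

Both lower bounds pass to a weak limit of the scaled information and the scaled error of the average gain. With a known horizon, we apply Lemma 4.1 to the average gain. With an unknown horizon, we apply it to an extrapolation of two successive average gains and then average over horizons on a logarithmic scale.

The upper bound for PPC is an expansion of least squares. For ECE, Lemma 4.2 turns the epochwise estimation errors into martingale increments. Gaussian augmentation makes them independent Gaussian matrices, and convexity shows that this can only increase the loss. We send $T\to\infty$ before $\beta\downarrow1$.

## 10 Discussion

### 10.1 Why the Horizon Matters

With a known horizon, all information can be bought at the start, and the average gain equals the final estimate to first order. A horizon-free strategy must keep buying information, so its estimate keeps moving and the average gain lags behind. Overshooting shortens this lag and produces information at the same time.

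### 10.2 Scope

The proof of Theorem 6.2 uses only that the $w_t$ are i.i.d., centered, and sub-Gaussian with covariance $W$. Gaussian noise is therefore least favorable among such laws. The lower bounds require every entry of $\theta$ to be unknown. If $A$ or $B$ is known, the shift is unavailable and logarithmic regret can be possible (Cassel et al., 2020).

## 11 Conclusion

We showed that the optimal regret of adaptive linear-quadratic control is $(\Gamma+o(1))\sqrt T$ under the minimax and Bayes criteria, and that one strategy attains both values. An unknown horizon costs a factor of at least $3/(2\sqrt2)$, which is sharp under the Bayes criterion for large effective dimension. The exact horizon-free constant in fixed dimension remains open.

## Appendix A Proofs of the Auxiliary Results

**Proof of Lemma 3.2.** The derivative of the Riccati equation with respect to $P$ is $X\mapsto X-F^\top XF$. It is invertible because $F$ is stable, so the implicit function theorem gives smoothness.

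Differentiate the identities
$$P=Q+K^\top RK+F^\top PF,\qquad RK+B^\top PF=0$$
in the direction $[-\Delta K,\ \Delta]$. In the first, the terms containing $dK$ cancel by the second, and $dA+dB\,K=0$. Hence $dP=F^\top dP\,F$, so $dP=0$. The second identity then gives $\Lambda\,dK+\Delta^\top PF=0$. Taylor's theorem completes the proof. ∎

**Proof of Lemma 3.3.** Write $c_t=x_t^\top Qx_t+u_t^\top Ru_t$, $J=\operatorname{tr}(PW)$, and $v_t=\Lambda^{1/2}(u_t-Kx_t)$. Completing the square gives
$$c_t+\mathbb E[x_{t+1}^\top Px_{t+1}\mid x_t,u_t]=x_t^\top Px_t+J+|v_t|^2.$$
Summing yields $\mathrm{Regret}_T=\mathbb EL_T-\mathbb E\,x_T^\top Px_T$ when the expected cost is finite. Otherwise both the regret and $\mathbb EL_T$ are infinite.

Choose $c\in(0,1)$ with $Q\succeq cP$ on the compact set, and put $\lambda_t=1-(1-c)^{T-t}$. Multiply the identity by $\lambda_{t+1}$ and add $(1-\lambda_{t+1})c_t\ge(1-\lambda_{t+1})c\,x_t^\top Px_t$. This gives
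$$\mathbb Ec_t+\lambda_{t+1}\mathbb E\,x_{t+1}^\top Px_{t+1}\ge\lambda_t\mathbb E\,x_t^\top Px_t+\lambda_{t+1}(J+\mathbb E|v_t|^2).$$
Since $\lambda_T=0$ and $x_0=0$, summing gives $\mathrm{Regret}_T\ge\sum_t\lambda_{t+1}\mathbb E|v_t|^2-J/c$. We drop the last $\lceil\sqrt T\rceil$ terms. ∎

**Increments of the information.** For $t<t'$ and any $K'$, put $E=K'-\bar K_t$, $b_s=u_s-K'x_s$, and $Y=\sum_{t\le s<t'}b_sx_s^\top$. Then $(\bar K_{t'}-K')V_{t'}=Y-EV_t$. Subtracting (1) at the two times gives
$$G_{t'}-G_t=EV_tE^\top+\sum_{t\le s<t'}b_sb_s^\top-(Y-EV_t)V_{t'}^{-1}(Y-EV_t)^\top.\tag{3}$$
For $K'=\bar K_{t'}$ we have $Y=EV_t$. If $V_{t'}-V_t$ is invertible, the matrix Cauchy–Schwarz inequality gives $\sum b_sb_s^\top\succeq Y(V_{t'}-V_t)^{-1}Y^\top$. Therefore
$$G_{t'}-G_t\succeq(\bar K_{t'}-\bar K_t)\big(V_t+V_t(V_{t'}-V_t)^{-1}V_t\big)(\bar K_{t'}-\bar K_t)^\top.\tag{4}$$

**Proof of Lemma 4.2.** Apply (3) with $t'=t+1$ and $K'=\bar K_t$. Since $1-x_t^\top V_{t+1}^{-1}x_t=(1+x_t^\top V_t^{-1}x_t)^{-1}$, we get $G_{t+1}-G_t=\rho_t\rho_t^\top$.

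Under $\mathbb G$, given $B$ and the history, $A$ is Gaussian with mean $\bar F_t-B\bar K_t$, and $Ax_t$ has covariance $(x_t^\top V_t^{-1}x_t)W$. Hence $x_{t+1}-\bar F_tx_t-B(u_t-\bar K_tx_t)$ is centered Gaussian with covariance $(1+x_t^\top V_t^{-1}x_t)W$. ∎

## Appendix B Minimax and Bayes Lower Bounds

### B.1 Proof of Lemma 4.1

*Step 1 (Averaging under the prior).* Fix $\varepsilon>0$. Draw $O\sim H$ and set
$$\theta=O+(\varepsilon\sqrt N)^{-1/2}W^{1/2}\Xi_0,$$
where $\Xi_0$ is an independent standard Gaussian matrix. Run the strategy on $\theta$ without revealing $O$.

The density of $\theta$ converges in $L^1$ to that of $H$, because translation is continuous in $L^1$. The law of $\theta$ and the trajectory is therefore within $o(1)$ of $\mathbb P_H$ in total variation. The hypotheses of the lemma thus hold under the new law, and we work under it.

*Step 2 (The shift).* Given $O$, the seed, and the history up to $x_t$, the density of $\theta$ is proportional to
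$$\exp\Big(-\frac12\sum_{s<t}|W^{-1/2}(x_{s+1}-Ax_s-Bu_s)|^2-\frac{\varepsilon\sqrt N}2|W^{-1/2}(\theta-O)|^2\Big).$$
Condition also on $A+B\bar K_t$, and call the resulting $\sigma$-algebra $\mathcal F$. Given $\mathcal F$, the parameter varies only in the directions $[-\Delta\bar K_t,\ \Delta]$. The quadratic part of the exponent in these directions is $-\frac12\operatorname{tr}(W^{-1}\Delta\Pi_N\Delta^\top)$, where
$$\Pi_N=\sum_{s<t}(u_s-\bar K_tx_s)(u_s-\bar K_tx_s)^\top+\varepsilon\sqrt N(I+\bar K_t\bar K_t^\top).$$
Consequently,
$$\theta=\theta^++[-\Delta\bar K_t,\ \Delta],\qquad \Delta=W^{1/2}\Xi\,\Pi_N^{-1/2},$$
where $\theta^+$ is $\mathcal F$-measurable and $\Xi$ is standard Gaussian and independent of $\mathcal F$. By (1),
$$\varepsilon\sqrt N\,I\preceq\Pi_N\preceq G_t+\varepsilon\sqrt N(I+\bar K_t\bar K_t^\top).$$

*Step 3 (The limit).* We have $\Delta=O_p(N^{-1/4})$ and $\bar K_t-K\to0$ in probability. Lemma 3.2 gives
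$$N^{1/4}(\check K-K(\theta))=Y_N-\mathcal L(N^{1/4}\Delta)+o_p(1),\qquad Y_N=N^{1/4}(\check K-K(\theta^+)).$$
We set $K(\theta^+)=0$ on the event, of vanishing probability, that $\theta^+$ is not stabilizable.

The vector $(O,N^{-1/2}G_t,N^{-1/2}\Pi_N,Y_N)$ is tight and independent of $\Xi$. Also, $O-\theta\to0$ in probability. Along a subsequence we obtain
$$X=Y-\mathcal L(W^{1/2}\Xi\,\Pi^{-1/2}),$$
where $\Xi$ is independent of $(\theta,G,\Pi,Y)$ and $\varepsilon I\preceq\Pi\preceq G+\varepsilon(I+KK^\top)$. Therefore
$$\mathbb E[\|X\|_\theta^2\mid\theta,G,\Pi,Y]=\|Y\|_\theta^2+\gamma\operatorname{tr}(\Lambda^{-1}\Pi^{-1})\ge\frac{\gamma p^2}{\operatorname{tr}(\Lambda\Pi)}\ge\frac{\gamma p^2}{\operatorname{tr}(\Lambda G)+C\varepsilon}.$$
The law of $(\theta,G,X)$ does not depend on $\varepsilon$. Condition on $(\theta,G)$ and let $\varepsilon\downarrow0$. ∎

### B.2 Completion of the Lower Bounds

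**Lemma B.1 (Tightness).** Suppose that $t/N\to s\in(0,\infty)$ and $\mathbb E_HL_t\le(\varrho+o(1))\sqrt N$. Then $V_t/N-s\Sigma\to0$ in probability, and $(\theta,N^{-1/2}G_t,N^{1/4}(\bar K_t-K))$ is tight. Every limit $(\theta,G,X)$ satisfies
$$\mathbb E\big[\operatorname{tr}(\Lambda G)+s\|X\|_\theta^2\big]\le\varrho.$$

*Proof.* Let $x_{i+1}^\circ=Fx_i^\circ+w_i$ with $x_0^\circ=0$. The difference $x_i-x_i^\circ$ is the response of the stable matrix $F$ to the inputs $B(u_i-Kx_i)$. Hence $\sum_{i<t}|x_i-x_i^\circ|^2\le CL_t=o_p(N)$. The law of large numbers for $x^\circ$ gives the limit of $V_t/N$. Tightness follows from (2), and the last claim from Fatou's lemma. ∎

**Proof of Theorem 7.1.** Take a subsequence along which the scaled Bayes regret converges to its limit inferior $\varrho$, which we may assume finite. Put $t=N=T-\lceil\sqrt T\rceil$. By Lemma 3.3, Lemma B.1 applies with $s=1$. Pass to a limit $(\theta,G,X)$ and apply Lemma 4.1 with $\check K=\bar K_t$. Then
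$$\varrho\ge\mathbb E\Big[\operatorname{tr}(\Lambda G)+\frac{\gamma p^2}{\operatorname{tr}(\Lambda G)}\Big]\ge\mathbb E\big[2p\sqrt\gamma\big]=\int\Gamma\,dH.\qquad∎$$

**Proof of Theorem 6.1.** Apply Theorem 7.1 to the uniform prior on a small ball in the interior of $\mathcal K$. Shrink the ball, vary its center, and use the continuity of $\Gamma$. ∎

## Appendix C Horizon-Free Lower Bound

Let $\varrho$ be the limit superior in Theorem 8.1, which we may assume finite. Lemma 3.3 gives $\limsup_t\mathbb E_HL_t/\sqrt t\le\varrho$. Put $c=\frac12\int\Gamma\,dH$, fix $\beta\in(1,3/2)$, and let $a=1-\beta^{-1}$.

Apply Lemma B.1 at the times $\lfloor\beta^jN\rfloor$ for $j\ge0$. A diagonal argument gives a joint limit $(\theta,(G^{(j)},X^{(j)})_{j\ge0})$. The numbers
$$\mathsf g_j=\beta^{-j/2}\,\mathbb E\operatorname{tr}(\Lambda G^{(j)}),\qquad \mathsf y_j=\beta^{j/2}\,\mathbb E\|X^{(j)}\|_\theta^2$$
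satisfy $\mathsf g_j+\mathsf y_j\le\varrho$.

In the limit, the middle matrix in (4), divided by $N$, is $(\beta^j/a)\Sigma$. Taking traces against $\Lambda$ gives
$$\beta^{j/2}\,\mathbb E\|X^{(j+1)}-X^{(j)}\|_\theta^2\le a(\sqrt\beta\,\mathsf g_{j+1}-\mathsf g_j).\tag{5}$$

Let $\kappa=2/(5a)>1$. At time $\lfloor\beta^{j+1}N\rfloor$, use the estimator
$$\check K=(1-\kappa)\bar K_{\lfloor\beta^jN\rfloor}+\kappa\bar K_{\lfloor\beta^{j+1}N\rfloor}.$$
Its limiting error $X$ satisfies
$$\|X\|_\theta^2=(1-\kappa)\|X^{(j)}\|_\theta^2+\kappa\|X^{(j+1)}\|_\theta^2+\kappa(\kappa-1)\|X^{(j+1)}-X^{(j)}\|_\theta^2.$$
Lemma 4.1 and the Cauchy–Schwarz inequality give $\mathbb E\|X\|_\theta^2\ge c^2/\mathbb E\operatorname{tr}(\Lambda G^{(j+1)})$. Together with (5), this yields
$$(1-\kappa)\mathsf y_j+\kappa\beta^{-1/2}\mathsf y_{j+1}+\kappa(\kappa-1)a(\sqrt\beta\,\mathsf g_{j+1}-\mathsf g_j)\ge\frac{c^2}{\sqrt\beta\,\mathsf g_{j+1}}.$$

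Average over $0\le j<J$. Let $J\to\infty$ along a subsequence on which the averages of $\mathsf g_j$ and $\mathsf y_j$ converge to $\mathsf g$ and $\mathsf y$. Both sequences are bounded, so a shift of the index does not affect these limits. Jensen's inequality gives
$$\big(1-\kappa(1-\beta^{-1/2})\big)\mathsf y+\kappa(\kappa-1)a(\sqrt\beta-1)\mathsf g\ge\frac{c^2}{\sqrt\beta\,\mathsf g},\qquad \mathsf g+\mathsf y\le\varrho.$$

Now let $\beta\downarrow1$ along a sequence on which $(\mathsf g,\mathsf y)$ converges. The two coefficients tend to $4/5$ and $2/25$, so the limits satisfy $\mathsf y\ge\frac54c^2/\mathsf g-\frac1{10}\mathsf g$. Therefore
$$\varrho\ge\frac9{10}\mathsf g+\frac{5c^2}{4\mathsf g}\ge2c\sqrt{\frac98}=\frac3{2\sqrt2}\int\Gamma\,dH.\qquad∎$$

## Appendix D Upper Bound for PPC

### D.1 Estimates for One Block

Fix a compact subset of $\Theta$. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(N^{-q})$ for every $q$, uniformly over this set. Following Erdős et al. (2013), we write $X\prec b$, or $X=O_\prec(b)$, if $|X|\le N^\varepsilon b$ w.o.p. for every $\varepsilon>0$. If $b$ is a power of $N$ and $\mathbb E|X|^2$ is polynomially bounded, then $X\prec b$ implies $\mathbb E|X|=O(N^\varepsilon b)$.

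Both algorithms always satisfy $|u_t-K_0x_t|\le C(1+\ell)^2(1+|\eta_t|)$. Since $A+BK_0$ is stable, every moment of $x_t$ and $u_t$ is at most polylogarithmic in $N$ for $t\le CN$. In particular, these variables are $\prec1$.

**Lemma D.1 (Regression estimates).** Consider a pilot, or a guarded block that follows a pilot or another block covered by this lemma. Let its length be $m\le CN$ and its gain and covariance be $(K',S)$. For a pilot these are $(K_0,I)$. For a block, assume $|K'-K|+|S|\prec N^{-1/6}$.

Then w.o.p. the guard is not triggered. With $\zeta_t=(x_t,\eta_t)$,
$$\sum\zeta_t\zeta_t^\top=m\operatorname{diag}(\Sigma',I)+O_\prec(\sqrt m),\qquad \sum w_t\zeta_t^\top\prec\sqrt m,\qquad \sum w_tw_t^\top=mW+O_\prec(\sqrt m).$$
Here $\Sigma'=F'\Sigma'F'^\top+BSB^\top+W$ with $F'=A+BK'$. For a block, $\Sigma'=\Sigma+O(|K'-K|+|S|)$.

*Proof.* By compactness, w.o.p. the powers of $F'$ decay geometrically with uniform constants. Also, w.o.p. all $|w_t|$ and $|\eta_t|$ are at most $\log N$. A pilot starts from a state $\prec1$, so it ends with $|x_t|\le C\log N$. The next block then keeps $|x_t|\le C'\log N<\ell$, and so does the block after it.

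The sums of $x_t\eta_t^\top$, $x_tw_t^\top$, $w_t\eta_t^\top$, $\eta_t\eta_t^\top-I$, and $w_tw_t^\top-W$ are martingales. Burkholder's inequality shows that they are $\prec\sqrt m$. Expanding $x_{t+1}x_{t+1}^\top$ and summing shows that $X=\sum x_tx_t^\top$ satisfies
$$X=F'XF'^\top+m(BSB^\top+W)+O_\prec(\sqrt m).$$
Inverting this Lyapunov equation proves the remaining claims. ∎

Regressing on $(x_t,u_t)$ is equivalent to regressing on $\zeta_t$. Lemmas D.1 and 3.2 therefore show that
$$\text{all pilot estimates are within }O_\prec(N^{-1/5})\text{ of their targets.}\tag{6}$$

### D.2 Proof of Theorem 6.2

The pilot has loss $\prec T^{2/5}$. In the probing block, $u_t-Kx_t=(\tilde K-K)x_t+S^{1/2}\eta_t$ w.o.p. By (6) and Lemma D.1, its loss is
$$m\operatorname{tr}(\Lambda S)+O_\prec(mT^{-2/5})=p\sqrt{\gamma T}+O_\prec(T^{7/20}).$$

Write $\hat\theta=\theta+[E-\Delta\tilde K,\ \Delta]$. The least-squares equations give
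$$[E,\ \Delta S^{1/2}]=\Big(\sum w_t\zeta_t^\top\Big)\Big(\sum\zeta_t\zeta_t^\top\Big)^{-1}.$$
Hence $E\prec T^{-3/8}$ and $\Delta S^{1/2}=m^{-1}\sum w_t\eta_t^\top+O_\prec(m^{-1})$.

Put $\Xi=m^{-1/2}W^{-1/2}\sum w_t\eta_t^\top$. Its entries are uncorrelated with unit variance. By (6),
$$\Delta=(\gamma T)^{-1/4}W^{1/2}\Xi\Lambda^{1/2}+O_\prec(T^{-9/20}).$$
Lemma 3.2 now gives
$$\Lambda^{1/2}(K(\hat\theta)-K)\Sigma^{1/2}=-(\gamma T)^{-1/4}\,\Xi^\top M^\top+O_\prec(T^{-3/8}).$$

In the last block, Lemma D.1 gives $\sum x_tx_t^\top=T\Sigma+O_\prec(T^{3/4})$. Its loss is therefore $\sqrt{T/\gamma}\,|M\Xi|^2+O_\prec(T^{3/8})$. Adding the three phases,
$$L_T=p\sqrt{\gamma T}+\sqrt{T/\gamma}\,|M\Xi|^2+O_\prec(T^{2/5}).$$
Since $\mathbb E|M\Xi|^2=p\gamma$, taking expectations and applying Lemma 3.3 proves the theorem. ∎

## Appendix E Upper Bound for ECE

We prove Theorem 8.2. Throughout, $N=t_j$, and $\prec$ refers to $\mathbb P_H$. Assumption 3.4 implies $\mathbb P_H\le C\,\mathbb G$. Constants may depend on $\beta$ and $H$.

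We use two summation rules.

- When we sum over epochs, the rounds before time $N^{1/4}$ contribute $\prec N^{1/4}$. The estimates for the later epochs hold simultaneously w.o.p.
- Suppose that $\xi_{j+1}=\lambda\xi_j+f_j$ with $0\le\lambda\le\beta^{-1/2}$ and a bounded initial value. If $\max_{i\le j}|f_i|\prec1$ and $f_j\prec N^{-s}$ with $0<s<1/2$, then $\xi_j\prec N^{-s}$.

For the second rule, choose $\nu>0$ with $(1-\nu)/2>s$. The epochs with $t_i\ge N^\nu$ contribute a geometric sum $\prec N^{-s}$. The others contribute $\prec N^{-(1-\nu)/2}$.

### Step 1: Preliminary rates

By (6) and step 2 of Algorithm 2, $\hat K_j-K\prec N^{-1/6}$. We have $K^\circ_{j+1}=(1-ak)K_j^\circ+ak\hat K_j$ with $0<1-ak\le\beta^{-1}$. Hence $K_j^\circ-K$ and $U_j$ are $\prec N^{-1/6}$. Also, $S_j\prec N^{-1/2}$.

Lemma D.1 thus applies to the block. With sums over the whole epoch, including its pilot,
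$$\sum x_tx_t^\top=m_j\Sigma+O_\prec(N^{5/6}),\qquad \sum(u_t-K_j^{\mathrm{ep}}x_t)x_t^\top\prec N^{2/5}.\tag{7}$$
Summing over epochs gives $V_{t_j}=t_j\Sigma+O_\prec(N^{5/6})$ and
$$(\bar K_{t_j}-K)V_{t_j}=\sum_{i<j}m_i(K_i^{\mathrm{ep}}-K)\Sigma+O_\prec(N^{2/3}).$$
The update $K^\circ_{j+1}=\beta^{-1}K_j^\circ+aK_j^{\mathrm{ep}}$ gives $\sum_{i<j}m_i(K_i^{\mathrm{ep}}-K)=t_j(K_j^\circ-K)+O_\prec(1)$. Therefore
$$\bar K_{t_j}-K_j^\circ\prec N^{-1/3}.\tag{8}$$
Finally,
$$\bar F_{t_j}-A-B\bar K_{t_j}=\Big(\sum_{s<t_j}w_sx_s^\top-A\Big)V_{t_j}^{-1}\prec N^{-1/2}.\tag{9}$$

### Step 2: Information in one epoch

Define the planned information $I_j=at_jU_j\tilde\Sigma U_j^\top+m_jS_j$. It is known when the block starts, and
$$\tilde\Lambda^{1/2}I_j\tilde\Lambda^{1/2}=\tau_jI+\big(at_j\tilde\Lambda^{1/2}U_j\tilde\Sigma U_j^\top\tilde\Lambda^{1/2}-\tau_jI\big)_+\succeq\tau_jI.\tag{10}$$
In particular, $I_j^{-1}\prec N^{-1/2}$.

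Apply (3) to the epoch with $K'=K_j^{\mathrm{ep}}$. By (8), $E=U_j+O_\prec(N^{-1/3})$. By (7), the terms containing $Y$ are $\prec N^{2/5}$. Lemma D.1 gives $\sum b_sb_s^\top=m_jS_j+O_\prec(N^{2/5})$. Hence
$$G_{t_{j+1}}-G_{t_j}=E\big(at_j\Sigma+O_\prec(N^{5/6})\big)E^\top+m_jS_j+O_\prec(N^{2/5}).$$
The definition of $I_j$ gives $\sqrt N\,I_j^{-1/2}U_j\prec1$, while $\sqrt N\,I_j^{-1/2}(E-U_j)\prec N^{-1/12}$. It follows that
$$I_j^{-1/2}(G_{t_{j+1}}-G_{t_j})I_j^{-1/2}=I+O_\prec(N^{-1/12}).\tag{11}$$
By Lemma 4.2, the same estimate holds for $\sum\rho_t\rho_t^\top$ over the block alone. Indeed, (3) with $K'=\bar K_{t_j}$ shows that the pilot contributes $\prec N^{2/5}$.

### Step 3: Gaussian augmentation

Put $\epsilon_N=N^{-1/20}$. Let $\sum'$ denote the sum over the block, stopped before the first round at which the running sum of $\rho_t\rho_t^\top$ would cease to be $\preceq(1+\epsilon_N)I_j$. This rule is predictable. By (11), w.o.p. it omits no round. Define
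$$D_j=\Big(\frac{\tau_j}{1+\epsilon_N}\Big)^{1/2}I_j^{-1}\tilde\Lambda^{-1/2},\qquad Z_j=W^{-1/2}\sum{}'\omega_t\rho_t^\top D_j,\qquad \Omega_j=D_j^\top\Big(\sum{}'\rho_t\rho_t^\top\Big)D_j.$$
By (10), $\Omega_j\preceq I$. Set $Z_j=0$ and $\Omega_j=0$ if the pilot quantities are undefined, and for all integers $j<j_0$.

Let $\Xi_j'$ be standard Gaussian matrices, independent of each other and of everything else. Put
$$\Xi_j=Z_j+\Xi_j'(I-\Omega_j)^{1/2}.$$
Under $\mathbb G$, the $\Xi_j$ are independent standard Gaussian matrices. To see this, fix a $d\times p$ matrix $X$. By Lemma 4.2, the partial sums defining $Z_j$ and $\Omega_j$ make
$$\exp\Big(\mathrm i\operatorname{tr}(X^\top Z_j)+\tfrac12\operatorname{tr}(X\Omega_jX^\top)\Big)$$
a bounded martingale. Integrating out $\Xi_j'$ shows that the conditional characteristic function of $\Xi_j$, given the past, is $\exp(-|X|^2/2)$.

The corresponding real exponential martingale gives sub-Gaussian tails for $Z_j$ and for $\sum'\omega_t\rho_t^\top I_j^{-1/2}$. Both are therefore $\prec1$ under $\mathbb P_H$ as well.

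Put $g_j=\alpha\sqrt\gamma\,\beta^{j/2}$ and $\bar\tau_j=g_{j+1}-g_j$. Equations (6) and (11) give
$$B_j^\dagger-B=\bar\tau_j^{-1/2}W^{1/2}Z_j\Lambda^{1/2}+O_\prec(N^{-3/10}).\tag{12}$$

### Step 4: Linearization

Define $e_j$ and $o_j$, both zero for $j\le j_0$, by
$$e_j=-\frac1{g_j}\sum_{i<j}\bar\tau_i^{1/2}Z_i^\top M^\top,\qquad o_{j+1}=(1-ak)o_j+ak\,e_j.$$
The estimate $\hat B_j$ gives weight $\bar\tau_i/g_j$ to $B_i^\dagger$. By (12), $\hat B_j-B\prec N^{-1/4}$.

Lemma 3.2 and (9) show that $\hat K_j$, before any replacement, equals $K+\mathcal L(\hat B_j-B)+O_\prec(N^{-5/12})$. By (6), w.o.p. it is not replaced. The second summation rule then gives
$$\Lambda^{1/2}(\hat K_j-K)\Sigma^{1/2}=e_j+O_\prec(N^{-3/10}),\qquad \Lambda^{1/2}(K_j^\circ-K)\Sigma^{1/2}=o_j+O_\prec(N^{-3/10}).$$
Put $h_j=e_j-o_j$. Substituting into (2) and using (8), (10), and (11), we obtain
$$L_{t_j}=\beta^j|o_j|^2+\sum_{j_0\le i<j}\Big(p\bar\tau_i+\operatorname{tr}\big(ak^2\beta^ih_ih_i^\top-\bar\tau_iI\big)_+\Big)+O_\prec(N^{9/20}).\tag{13}$$

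### Step 5: Evaluation

The map $h\mapsto\operatorname{tr}(hh^\top-\tau I)_+=\max_{0\preceq\Pi\preceq I}\operatorname{tr}\big(\Pi(hh^\top-\tau I)\big)$ is convex. Hence the main term of (13) is convex in $(Z_i)$. Moreover, $Z_i$ is the conditional expectation of $\Xi_i$ given $\theta$ and the trajectory. By Jensen's inequality, replacing every $Z_i$ by $\Xi_i$, with the linear recursions run from $i=-\infty$, can only increase the expectation.

After this replacement, $\theta$ may be treated as independent of the $\Xi_i$ in the limit. For a bounded function $f$, the reverse martingale theorem and the zero–one law give
$$\mathbb E_{\mathbb G}[f(\theta)\mid\Xi_i,\ i\ge n]\to\mathbb E_{\mathbb G}f(\theta)\quad\text{in }L^1.$$
The density $d\mathbb P_H/d\mathbb G$ is a bounded function of $\theta$. Thus, under $\mathbb P_H$, the vector $(\theta,\Xi_{j-1},\dots,\Xi_{j-n})$ converges to the product of $H$ and Gaussian laws for each fixed $n$. In the scaled terms of (13), the coefficient of $\Xi_{j-n}$ decays geometrically in $n$. The bound $\mathbb P_H\le C\,\mathbb G$ supplies uniform integrability, so the expectations converge as well.

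Now fix $\theta$ and let $\Psi_i=-\gamma^{-1/2}\Xi_i^\top M^\top$. These matrices are i.i.d., and $\mathbb E\Psi_i\Psi_i^\top=I$. Each of $e_j,o_j,h_j$ is a scalar linear combination of them. Call the inner product of two coefficient sequences their covariance.

For $i\le j$, the covariance of $e_i$ and $e_j$ is $\sigma_j^2=\gamma/g_j$. The increments $e_{i+1}-e_i$ with $i<j$ are therefore uncorrelated with each other and with $e_j$, and their variances are $\sigma_i^2-\sigma_{i+1}^2$. Since $h_{j+1}=(1-ak)h_j+e_{j+1}-e_j$, the variance of $h_j$ is $\chi\sigma_j^2$, where
$$\chi=\frac{\sqrt\beta-1}{1-\sqrt\beta\,(1-ak)^2}.$$
The variance of $o_j$ is $(1+\chi)\sigma_j^2$. The definition of $\alpha$ gives $ak^2\beta^j\chi\sigma_j^2=\bar\tau_j$.

Put $\varsigma(\theta)=p^{-1}\mathbb E\operatorname{tr}(\Psi_0\Psi_0^\top-I)_+$. The loss is nondecreasing in time, so (13) and Lemma 3.3 give
$$\limsup_{T\to\infty}T^{-1/2}\int\mathrm{Regret}_T^{\mathrm{ECE}}dH\le\sqrt\beta\int p\sqrt\gamma\,\Big(\frac{1+\chi}\alpha+\alpha(1+\varsigma)\Big)dH.\tag{14}$$

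The rows of $\Psi_0$ are independent Gaussian vectors with covariance $MM^\top/\gamma$. Hence $\mathbb E|\Psi_0\Psi_0^\top-I|^2=p(p+1)/r$. The matrix $\Psi_0\Psi_0^\top-I$ has mean trace zero, so $p\varsigma$ is half its expected nuclear norm. This gives $\varsigma\le\frac12\sqrt{(p+1)/r}$. Also, $\varsigma\le p^{-1}\mathbb E\operatorname{tr}(\Psi_0\Psi_0^\top)=1$.

As $\beta\downarrow1$, we have $\chi\to1/9$ and $\alpha\to5/(3\sqrt2)$. The factor in parentheses in (14) tends to $\frac3{\sqrt2}\big(1+\frac59\varsigma\big)$, uniformly over $\varsigma\in[0,1]$. Since $p\sqrt\gamma=\Gamma/2$, the theorem follows. ∎
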